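# Complete Latin squares exist for all large orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Latin square of order $n$ exists for every sufficiently large $n$. In particular, row-complete Latin squares exist at all large prime orders, where no group-based example is possible. More generally, for each fixed $k$ and all large $n$, there are $n^{\Omega(n^2)}$ Latin squares of order $n$ in which no ordered pair of symbols occurs twice at the same nonzero displacement of length at most $k$.

## 1. Introduction

A Latin square is *row-complete* if every ordered pair of distinct symbols occurs exactly once in horizontally adjacent cells. It is *complete* if both it and its transpose are row-complete. It is *Roman-$k$* if, for each $d\le k$, every ordered pair occurs at most once at distance $d$ within rows [5]. The question of which orders admit such squares goes back to the work of Williams [12] on experimental design.

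**Previous results.**

* Complete Latin squares exist at all even orders (Williams [12], Gordon [7]). Ollis and Tripp [11] proved that a group-based complete Latin square of odd order $n>1$ exists if and only if there is a non-abelian group of order $n$. They note that all known complete squares are group-based, and that further progress on the spectrum needs a different approach. Müyesser and Pokrovskiy [9] later showed that every large non-abelian group gives a complete square. By [11], this yields no new orders.
* Row-complete Latin squares exist at all composite orders (Higham [8]), and not at orders $3,5,7$. The other odd primes are listed as open in [11]. We recall a report of an isolated example of order $11$, due to Best and Wanless, but we know of no infinite family of prime orders.
* Roman-$k$ squares exist when $n+1$ is prime. For $k=2$ they are also known for $n=2p$ with $p$ prime in certain residue classes, for even $n\le 50$, and for $n=21$. See [10, Theorem 2.2], which lists no other orders for $k\ge3$.

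We settle all three existence problems for large $n$. Call a Latin square $L$ *strongly $k$-complete* if, for every $(s,t)\ne(0,0)$ with $|s|,|t|\le k$, the ordered pairs
$$\big(L(i,j),\,L(i+s,j+t)\big),$$
taken over all positions where both cells exist, are all different and none has two equal entries.

**Theorem 1.** For every $k\ge1$ there are $n_0$ and $\delta>0$ such that, for every $n\ge n_0$, there are at least $n^{\delta n^2}$ strongly $k$-complete Latin squares of order $n$.

A square has exactly $n(n-1)$ horizontal adjacencies and as many vertical ones. Hence:

**Corollary.** Complete Latin squares exist at all but finitely many orders. For each fixed $k$, so do Latin squares that are Roman-$k$ in both rows and columns.

A group of order $n$ has a generating set of size at most $\log_2 n$, so there are only $\exp(O(n\log^2n))$ group-based Latin squares of order $n$. Thus almost all complete Latin squares are not group-based. Our $n_0$ is very large and we do not compute it, so the small orders remain open.

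**Outline.** We take a ring $R$ of characteristic $6$ with slightly more than $n$ elements, and order the rows and columns of its addition table by powers of two units. An $n\times n$ window of this table is nearly what we want. The bounded characteristic gives many trades of bounded size that preserve all pair counts (Section 2). We use them to turn the window into a Latin square (Section 4). Trades that touch one another change the pair counts in a controlled way, and this lets us remove the remaining repeated pairs (Section 5). All choices are made with the Lovász local lemma.

Ordering a field by powers of a primitive element is a classical device for R-sequencings [6]. Completing partial Latin squares by local trades goes back to Chetwynd and Häggkvist; see Bartlett [2]. The use of an algebraic structure rich in bounded trades is inspired by Keevash [3]. The only non-elementary results we use are the local lemma and the prime number theorem for a fixed arithmetic progression [4].

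**Conventions.** Fix $k$. We take $\varepsilon>0$ small in terms of $k$, then $q\ge 6/\varepsilon$ large in terms of $k$ and $\varepsilon$, and then $n$ large. *All constants in $O(\cdot)$ depend only on $k$.*

For $v=(s,t)\in\mathbb Z^2$ put $|v|=\max(|s|,|t|)$. Let $D=\{v:0<|v|\le k\}$, and let $D^+\subset D$ contain exactly one of each $v,-v$. A *$v$-pair* of an array is the ordered pair of entries in two cells at displacement $v$. It suffices to control the $v$-pairs for $v\in D^+$.

## 2. The algebraic model

### The ring

**Lemma 2.** For all large $n$ there is a product of finite fields $R=F_1\times F_2\times F_3$, of characteristics $2,2,3$ and sizes $q_i\ge q$, such that the numbers $q_i-1$ are pairwise coprime and
$$(1-\varepsilon)|R|\le n\le |R^\times|.$$

*Proof.* Since $\log3/\log4$ is irrational, there is a finite set $B$ of integers $b$ with $3^b\ge q$, independent of $n$, with the following property. For each large $n$, some $b\in B$ and some even $a$ satisfy
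$$(1-\varepsilon)2^a3^b\le n\le(1-\varepsilon/2)2^a3^b.$$
Let $N$ be the order of $2$ modulo the odd part of $3^b-1$. As $a$ is even, the Chinese remainder theorem gives a residue $\rho$ such that $\rho$ and $a-\rho$ are both coprime to $N$.

Only finitely many $N$ arise, and $a\to\infty$. So the prime number theorem for progressions gives a prime $a_1\equiv\rho\pmod N$ in $(a/2,2a/3)$. Put $a_2=a-a_1$. Then $a_1,a_2,N$ are pairwise coprime, and hence so are $2^{a_1}-1$, $2^{a_2}-1$ and $3^b-1$.

Take fields of sizes $2^{a_1},2^{a_2},3^b$. Finally, $|R^\times|\ge(1-3/q)|R|\ge n$. ∎

Put $m=|R|$. The group $R^\times$ is cyclic. Choose generators $\alpha,\beta$ of it such that
$$\text{the elements }\gamma_{(s,t)}=\beta^s-\alpha^t\quad(|s|,|t|\le 6k)\text{ are pairwise distinct in each }F_i. \tag{1}$$
To do so, take $\alpha$ primitive in each field. Condition (1) then excludes $O(1)$ values of $\beta$ in each field, while the number of primitive elements tends to infinity with $q$. Since $\gamma_0=0$, every other $\gamma_v$ in this range is a unit.

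### Cells

Elements of $\Pi=R^2$ are called *cells*. For $p=(g,h)$ and $v=(s,t)$ define
$$\operatorname{row}(p)=g,\qquad \operatorname{col}(p)=h,\qquad \sigma_vp=(\beta^sg,\alpha^th),\qquad \ell_v(p)=\beta^sg+\alpha^th .$$
The *base symbol* of $p$ is $\ell_0(p)=g+h$, so $\ell_v(p)$ is the base symbol of $\sigma_vp$. In an array indexed by $\Pi$, the cell at displacement $v$ from $p$ is $\sigma_vp$.

The cells $\sigma_vp$ with $v\in D$ are the *neighbours* of $p$. Two cells are *near* if they are equal or neighbours, and *far* otherwise.

By (1), any two of the linear forms $\operatorname{row}$, $\operatorname{col}$, $\ell_v$ ($|v|\le3k$) have unit determinant, so they form a coordinate system on $\Pi$. Also,
$$\sigma_vp\ne p\quad\text{if }0<|v|\le3k\text{ and both coordinates of }p\text{ are nonzero}. \tag{2}$$

For $v\in D$, let $P_v(a,b)$ be the unique cell with $\ell_0=a$ and $\ell_v=b$. Each $(a,b)\in R^2$ occurs exactly once as a $v$-pair of base symbols, and this occurrence starts at $P_v(a,b)$. We call that cell the *home* of the pair.

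Let
$$G=\{\beta^1,\dots,\beta^n\},\qquad H=S=\{\alpha^1,\dots,\alpha^n\}.$$
Our Latin square will have cell set $W=G\times H$, with $(\beta^i,\alpha^j)$ in position $(i,j)$, and symbol set $S$. Pairs in an array on $W$ are counted without wrapping around.

We need to keep a few pairs of symbols free. Call $(\alpha^i,\alpha^j)$, with $1\le i,j\le n$, *spare* if $j-i$ is congruent modulo $n$ to one of $0,1,\dots,8k^2$. Every spare pair has the form $(a,\lambda a)$ with $\lambda$ in
$$\Lambda=\{\alpha^i,\alpha^{i-n}:0\le i\le 8k^2\}.$$
A cell $p\in\Pi$ is called

* *defective* if $\ell_0(p)\notin S$, or $\ell_v(p)=\lambda\ell_0(p)$ for some $v\in D$ and $\lambda\in\Lambda$;
* a *hole* if it is defective and lies in $W$;
* *regular* if it lies in $W$ and is far from all defective cells;
* *good* if it is regular and its position $(i,j)$ satisfies $k<i,j\le n-k$.

In particular, the home of a spare pair is defective.

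A *symbol line* is a set $\{\ell_v=x\}$ with $|v|\le k$ and $x\in S$. A *standard line* is a symbol line, a row $\{\operatorname{row}=g\}$ with $g\in G$, or a column $\{\operatorname{col}=h\}$ with $h\in H$. Each standard line has $m$ cells.

A *flat* is a coset of a nonzero $R$-submodule of $\Pi$. A set $X\subseteq \Pi$ is *$\eta$-sparse* if $|X\cap F|\le\eta|F|$ for every flat $F$. Note that every nonzero $R$-module has at least $q$ elements.

**Lemma 3.**

(a) On any standard line, the proportion of cells that are not regular is $O(\varepsilon)$. On any symbol line, and on $\Pi$, the proportion that are not good is $O(\varepsilon)$.

(b) On any flat containing a regular cell, the proportion of cells that are not regular is $O(\varepsilon)$. The same holds with "good" in place of "regular".

*Proof.* Being regular, or good, is a conjunction of $O(1)$ conditions of two kinds.

1. $f(p)\in A$. Here $f$ is one of $\operatorname{row},\operatorname{col},\ell_w$ ($|w|\le k$), and $A$ consists of at least $(1-2\varepsilon)m$ consecutive powers of a generator of $R^\times$.
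2. $p\notin N$, where $N=\ker\big((\ell_v-\lambda\ell_0)\circ\sigma_w\big)$. This form is nonzero over each $F_i$, so $N$ is a product of one-dimensional subspaces of the $F_i^2$.

(a) On a standard line, the condition of the first kind on the defining form holds throughout. Every other form $f$ maps the line bijectively to $R$. The defining form takes a fixed unit value on the line, so the line meets each $N$ in at most one cell. The assertion about $\Pi$ is immediate.

(b) A flat containing a cell outside $N$ meets $N$ in a proportion at most $1/q$ of its cells. For a condition of the first kind, $f$ is equidistributed over a set $a+I$, where $a\in A$ and $I$ is an ideal. There is nothing to prove if $I=0$.

Otherwise, the units in $a+I$ form a coset of a subgroup of $R^\times$, of some order $r\ge(1-3/q)|I|$. Their exponents are equally spaced modulo $|R^\times|$. So at most $2\varepsilon r+1$ of them lie outside $A$. Since $|I|\ge q$, all but an $O(\varepsilon)$ proportion of $a+I$ lies in $A$. ∎

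### Trades

Let $\mathcal F=\{\operatorname{row},\operatorname{col}\}\cup\{\ell_v:v\in D\}$. For $f\in\mathcal F$, let $u_f\in\Pi$ be the vector with $\ell_0(u_f)=1$ and $f(u_f)=0$. These vectors are distinct. We have $u_{\rm row}=(0,1)$ and $u_{\rm col}=(1,0)$, and we write $u_v$ for $u_{\ell_v}$.

Let $U_0$ be the *additive group* generated by the differences $u_f-u_{f'}$, and put
$$U=U_0\cup(u_{\rm row}+U_0).$$
Since $6R=0$, we have $|U|\le2\cdot6^{|\mathcal F|}=O(1)$. This is the reason for our choice of ring.

For a cell $p$ with base symbol $x$, and for $y\ne x$, define the *trade*
$$T(p,y)=p+(y-x)U.$$
Each of its cells has base symbol $x$ or $y$. In an array where these cells carry their base symbols, to *perform* the trade is to exchange $x$ and $y$ on them.

**Lemma 4.** For each $f\in\mathcal F$, translation by $(y-x)u_f$ is a bijection from the $x$-cells of $T=T(p,y)$ to its $y$-cells, and it preserves $f$. Performing $T$ preserves the symbols in every row and column.

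Suppose also that all neighbours of cells of $T$ lie outside $T$ and carry their base symbols. Then, for every $v\in D$, performing $T$ preserves the multiset of $v$-pairs formed by cells of $T$ and their neighbours.

*Proof.* The first statement holds because $u_f+U_0=u_{\rm row}+U_0$ and $f(u_f)=0$. Taking $f=\operatorname{row}$ and $f=\operatorname{col}$ gives the second.

Two cells matched by $f=\ell_v$ start $v$-pairs $(x,b)$ and $(y,b)$ with the same $b$. The trade exchanges these two pairs. For the $v$-pairs that end in $T$, use $f=\ell_{-v}$. ∎

## 3. Tools for choosing trades

From now on, a *variable* is a uniformly random element of $R$, and different variables are independent. A *random cell* is a non-constant $R$-affine function of variables, with values in $\Pi$. It is uniformly distributed on a flat. The *load* of an indexed family $\Phi$ of random cells is
$$\max_{p\in\Pi}\ \sum_{\varphi\in\Phi}\Pr(\varphi=p).$$

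**Lemma 5.** For every $K$ there are $\eta_0,C>0$ such that the following holds whenever $0<\eta\le\eta_0$ and $q$ is large in terms of $K$ and $\eta$.

Let $\Phi$ be a finite family of random cells with load at most $\eta$. Let $\mathcal E$ be a finite family of events, each of probability at most $\eta$. Suppose that each member of $\Phi$ or $\mathcal E$ depends on at most $K$ variables, and that each variable affects at most $K$ members of each family.

Then the variables can be given values so that no event of $\mathcal E$ occurs, any two members of $\Phi$ with no common variable are far, and the set of values of $\Phi$ is $C\eta$-sparse.

*Proof.* The local lemma [1, Lemma 5.1.1] says that a finite collection of bad events can be avoided simultaneously if there are numbers $x_A\in[0,1)$ with
$$\Pr(A)\le x_A\prod_B(1-x_B)$$
for each bad event $A$, where $B$ ranges over the other bad events sharing a variable with $A$.

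Let $\nu(A)$ be the number of variables of $A$, and take $x_A=2^{\nu(A)}\Pr(A)$. It suffices to show that, for each variable, the sum of $x_A$ over the bad events involving it is at most $1/2$. Indeed, the product above is then at least $2^{-\nu(A)}$. We use three kinds of bad event.

First, take the events of $\mathcal E$. They contribute at most $K2^K\eta$ to the sum.

Second, for any two members of $\Phi$ with no common variable, take the event that they are near. By independence and the load bound, these contribute at most $K4^K(2k+1)^2\eta$.

Third, consider the *minimal flats of type $i$*, namely the cosets of one-dimensional subspaces of $F_i^2\subset\Pi$. Each has $q_i$ cells, and each cell lies on $q_i+1$ of them. Put $t_i=\lceil 2^{K+1}e\eta q_i\rceil$. For any $t_i+1$ members of $\Phi$ with pairwise disjoint variable sets, take the event that they lie on a common minimal flat of type $i$.

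By conditioning on a given member, we see that the events of type $i$ involving that member have total probability at most
$$(q_i+1)\frac{(\eta q_i)^{t_i}}{t_i!}\le(q_i+1)2^{-(K+1)t_i}.$$
So events of the third kind contribute at most $K2^K\sum_i(q_i+1)2^{-t_i}$.

The total is at most $1/2$ if $\eta$ is small and $q$ is large, so all bad events can be avoided.

Each member of $\Phi$ shares variables with at most $K^2$ members, itself included. Hence a minimal flat of type $i$ contains at most $K^2t_i\le K^22^{K+3}\eta q_i$ members. Every flat is a disjoint union of minimal flats, which gives the sparsity. ∎

Two random cells $\varphi,\psi$ are *related* if $\psi=\sigma_w\varphi$ holds identically for some $|w|\le k$. Related cells depend on exactly the same variables. An affine equation that is not an identity holds with probability at most $1/q$. Therefore
$$\text{two unrelated random cells are near with probability }O(\varepsilon). \tag{3}$$

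Call a family of random cells *well spread* if it has $O(\varepsilon m^2)$ members, each member is uniform on $\Pi$ or on a standard line, and each standard line is used by $O(\varepsilon m)$ members.

**Lemma 6.** Take a well spread family, and replace each member $p$ by the cells $p+du$. Here $d$ is uniform on $R$ and independent of $p$, and $u$ ranges over a fixed set of $O(1)$ vectors, possibly including $0$.

The resulting family has load $O(\varepsilon)$. Each $p+du$ is regular with probability $1-O(\varepsilon)$. If $p$ is uniform on $\Pi$ or on a symbol line, then $p+du$ is good with probability $1-O(\varepsilon)$.

*Proof.* Each cell lies on $O(1)$ standard lines, so the original family has load $O(\varepsilon)$. For each $u$, adding $du$ averages the sums $\sum_\varphi\Pr(\varphi=\cdot\,)$ over translates, which cannot increase their maximum.

Conditional on $p$, the cell $p+du$ either equals $p$ or is uniform on a flat through $p$. Now apply both parts of Lemma 3. ∎

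Finally, we use the *ladder decomposition* of an even cycle. A cycle $y_1y_2\cdots y_{2r}$ with $r\geq2$, whose edges have alternating signs, is the sum of the alternately signed $4$-cycles
$$y_i\,y_{i+1}\,y_{2r-i}\,y_{2r+1-i}\qquad(1\le i<r).$$
Each new edge appears once with each sign, and each vertex lies in at most two of these $4$-cycles.

## 4. Making the window Latin

**Proposition 7.** There are a Latin square $L_1$ on $W$ with symbol set $S$, and an $O(\varepsilon)$-sparse set $X=X_1\sqcup X_2$ of pairwise far cells, such that:

1. Every cell of $W$ that is neither a hole nor in $X_1$ carries its base symbol.
2. For each $v\in D^+$, no spare pair occurs as a $v$-pair of $L_1$, and no pair occurs more than twice.
3. Consider all $(v,a,b)$ with $v\in D^+$ for which $(a,b)$ occurs twice as a $v$-pair. Their homes $P_v(a,b)$ are distinct good cells of $X_2$.

*Proof.* Regard $G,H,S$ as three disjoint classes, and an entry of an array as a triple with one element from each class. Filling the non-holes of $W$ with their base symbols gives a partial Latin square. Its *leave* is the tripartite graph of pairs that are not covered by its triples.

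By Lemma 3(a), the leave has maximum degree $O(\varepsilon m)$. Each vertex has equally many edges to the two other classes. Orienting the edges $G\to H\to S\to G$, we can therefore decompose the leave into directed cycles, whose lengths are divisible by $3$.

**Step 1: a signed triangulation of the leave.** Consider one cycle $z_1\cdots z_{3r}$, with indices modulo $3r$. We call its vertices *constants*. For each $i$, introduce a new variable $y_i$, assigned to the class containing neither $z_i$ nor $z_{i+1}$. Take

* the positive triples $\{z_i,z_{i+1},y_i\}$ for all $i$;
* the negative triples $\{z_i,y_{i-1},y_i\}$ for all $i$;
* the positive triples $\{y_{3j-2},y_{3j-1},y_{3j}\}$ for $1\le j\le r$.

The signed sum of the pairs in these triples equals the given cycle plus
$$\sum_{j=1}^r\big(\{y_{3j-2},y_{3j}\}-\{y_{3j},y_{3j+1}\}\big).$$
This extra term vanishes if $r=1$. Otherwise it is an alternately signed $2r$-cycle, and we take its ladder decomposition. For each resulting $4$-cycle
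$$\{a,b\}-\{a',b\}+\{a',b'\}-\{a,b'\},$$
introduce a new variable $y$ in the third class. Cancel the $4$-cycle using the negative triples $\{a,b,y\},\{a',b',y\}$ and the positive triples $\{a',b,y\},\{a,b',y\}$.

Do this for every cycle, using new variables each time. By a *face* we mean one of these triples, or a pair in one of them that contains a variable. The following properties can be read off from the construction.

* **(A)** Each edge of the leave lies in one positive triple and no negative triple. Each pair that is a face lies in exactly one triple of each sign.
* **(B)** A negative triple contains at most one constant. A positive triple contains zero or two.
* **(C)** Each variable lies in $O(1)$ triples and each constant in $O(\varepsilon m)$. There are $O(\varepsilon m^2)$ triples in all.
* **(D)** All faces with a given set of variables are contained in a single triple.

**Step 2: the random cells.** We shall insert each negative triple into the partial square by a trade, and then replace the negative triples by the positive ones.

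For a triple $\tau=(g,h,x)$, listed as row, column and symbol, put
$$p_\tau=(g,h),\qquad c(\tau,u)=p_\tau+(x-g-h)u\quad(u\in U).$$
Let $\Phi_1$ consist of the cells $c(\tau,u)$ with $\tau$ negative and $u\in U$. These are the cells of the trades $T(p_\tau,x)$.

Let $\Phi_2$ consist of the homes of the pairs that the positive triples will create. Precisely, its members are as follows.

* Let $\tau=(g,h,x)$ be positive and let $w\in D$. Suppose either that $p_\tau$ involves a variable, or that $p_\tau$ is a hole and the position at displacement $w$ from it exists in the $n\times n$ array and is not a hole. If $w\in D^+$, include $P_w(x,\ell_w(p_\tau))=c(\tau,u_w)$. Otherwise include $P_{-w}(\ell_w(p_\tau),x)=\sigma_wc(\tau,u_w)$.
* For two holes at displacement $v\in D^+$ in the array, include $P_v(x,x')$, where $x,x'$ are the symbol variables of their positive triples.

The family $\Phi_2$ is well spread and uses no standard lines other than symbol lines. Indeed, each member is $P_v(a,b)$, where either $a,b$ are independent and uniform, or one is uniform and the other is a fixed element of $S$. A given element of $S$ arises $O(\varepsilon m)$ times as the symbol of a triple, by (C). It arises $O(\varepsilon m)$ times as the base symbol of a neighbour of a hole, by Lemma 3(a).

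Now let $\tau=(g,h,x)$ be negative, and put $d=x-g-h$. If $x$ is a variable, write $c(\tau,u)=p+du$ with $p=p_\tau$. If $x$ is a constant, write $c(\tau,u)=p+d(u-u_{\rm row})$ with $p=(g,x-g)$. In each case $d$ is uniform and independent of $p$, and the cells $p$ form a well spread family, by (B) and (C).

By Lemma 6, the family $\Phi=\Phi_1\sqcup\Phi_2$ has load $O(\varepsilon)$. Each member of $\Phi_1$ is regular, and each member of $\Phi_2$ is good, with probability $1-O(\varepsilon)$.

**Step 3: distinct members of $\Phi$ are unrelated.** A member arising from two holes is the only member that depends on both of its symbol variables. So we may disregard such members.

We have
$$c(\tau,u)=g(u_{\rm col}-u)+h(u_{\rm row}-u)+xu.$$
If $u\in\{0,u_{\rm row},u_{\rm col}\}$, this cell is determined by one pair in $\tau$, and it depends on every variable of that pair. For any other $u$ it depends on every variable of $\tau$. Thus each member is attached to a face, and depends on exactly the variables of that face. By (A), only one member is attached to any given pair.

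By (D), two distinct members with the same variables therefore have the form $\sigma_wc(\tau,u)$ and $\sigma_{w'}c(\tau,u')$, with a common $\tau$, with $u\ne u'$, and with $|w|,|w'|\le k$. If they are related, then
$$c(\tau,u')=\sigma_vc(\tau,u)\quad\text{identically, for some }|v|\le3k. \tag{4}$$
Here $v\neq0$, because $x-g-h$ is uniform and $u\ne u'$.

If $\tau$ is negative or $x$ is a variable, we can give the variables values with $g,h\ne0$ and $x=g+h$. Then (4) contradicts (2).

Otherwise $\tau$ is positive, and $x$ and one of $g,h$ are constants. Both $u$ and $u'$ lie in $\{0\}\cup\{u_f:f\in\mathcal F\}$, and by symmetry we may assume $u'\ne0$. Then (4) gives $\ell_v(c(\tau,u))=x$ identically. But $c(\tau,u)$ is non-constant and is confined to a row, a column, or the line $\{\ell_0=x\}$. The form $\ell_v$ is injective on each of these, a contradiction.

**Step 4: the square.** Let $\mathcal E$ consist of the following events:

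* a variable takes a value outside its class;
* a member of $\Phi_1$ is not regular;
* a member of $\Phi_2$ is not good;
* two members of $\Phi$ with a common variable are near.

Each has probability $O(\varepsilon)$, using (3) for the last. Apply Lemma 5 with $K=O(1)$ and $\eta=O(\varepsilon)$. The members of $\Phi$ become pairwise far. Let $X_1,X_2$ be the sets of values of $\Phi_1,\Phi_2$. Their union is $O(\varepsilon)$-sparse.

Perform the trade $T(p_\tau,x)$ for every negative $\tau=(g,h,x)$. These trades are disjoint and consist of non-holes of $W$. By Lemma 4, we obtain a partial Latin square with the same leave, and it contains all the negative triples, in distinct cells.

Delete the negative triples and insert the positive ones. By (A), every pair from two different classes is now covered exactly once. We have a Latin square $L_1$ satisfying property 1.

Call the cells of the positive triples *rewritten*. Call an occurrence of a $v$-pair in $L_1$, with $v\in D^+$, *new* if it involves a rewritten cell, and *old* otherwise.

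A rewritten cell is a hole or lies in $X_1$. Every cell of $X_1$ is far from all holes and from the rest of $X_1$. Hence every new occurrence was accounted for in the definition of $\Phi_2$, and different new occurrences have different members of $\Phi_2$ as homes. So the new $v$-pairs are distinct. None is spare, because their homes are good.

For the old pairs, perform the same trades on the array of base symbols on all of $\Pi$. By Lemma 4, each pair still occurs exactly once as a $v$-pair in this array. The square $L_1$ agrees with it outside the rewritten cells, so the old $v$-pairs are distinct.

A spare pair has a defective home, which is far from $X_1$. Its unique occurrence in the array on $\Pi$ therefore still starts at its home. That cell is a hole or lies outside $W$, so no old pair is spare.

A repeated pair thus has exactly one old and one new occurrence. Properties 2 and 3 follow. ∎

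## 5. Removing the repeated pairs

Fix $L_1$ and $X$ as in Proposition 7. For $v\in D^+$, let $M_v$ be the $S\times S$ matrix that counts the $v$-pairs of $L_1$. We first choose the counts to aim for.

**Lemma 8.** There is a $0/1$ matrix $N_v$ that has the same row and column sums as $M_v$, has zero diagonal, and equals $1$ on all non-spare pairs.

*Proof.* Let $v=(s,t)$ and $d=|s|+|t|$. The cells that do not start a $v$-pair split into $|s|$ rows and $|t|$ column segments of length $n-|s|$. The same is true of the cells that do not end a $v$-pair.

Let $A_0,\dots,A_{d-1}$ and $B_0,\dots,B_{d-1}$ be the respective sets of symbols in these pieces. Order them so that $A_0=B_0=S$ and $|A_i|=|B_i|\ge n-k$. Row $a$ of $M_v$ has sum $n-\#\{i:a\in A_i\}$, and column $b$ has sum $n-\#\{i:b\in B_i\}$.

Order $S$ by the exponents $1,\dots,n$. Let $\Gamma_i$ be the matrix of the matching that sends the $j$th element of $A_i$ to the $(j+4ik)$th element of $B_i$, counted cyclically. Then $\Gamma_0$ is the identity.

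For $i\ge1$, the exponent differences in $\Gamma_i$ lie in $[4ik-k,\,4ik+2k]$ modulo $n$. These intervals are disjoint subsets of $[1,8k^2]$. So the matchings are disjoint and consist of spare pairs. Take $N_v=J-\sum_i\Gamma_i$, where $J$ is the all-ones matrix. ∎

**Proposition 9.** There is a Latin square $L_2$ on $W$ whose $v$-pairs are counted by $N_v$ for every $v\in D^+$. In particular, $L_2$ is strongly $k$-complete. All but $O(\varepsilon m^2)$ of its cells carry their base symbols.

*Proof.* **Step 1: decomposition into switches.** The matrix $M_v-N_v$ has entries in $\{0,\pm1\}$, zero diagonal, and zero row and column sums. Its $+1$ entries are exactly the repeated pairs. Their homes lie in the sparse set $X$, and symbol lines are flats. So each row and column has $O(\varepsilon m)$ nonzero entries.

View this matrix as a signed bipartite graph on a left and a right copy of $S$, and decompose it into alternately signed cycles. For each cycle $z_1\cdots z_{2r}$, introduce new variables $y_1,\dots,y_{2r}$, with $y_i$ on the side opposite to the constant $z_i$. With suitable alternating signs, the cycle is the sum of the $4$-cycles $z_iz_{i+1}y_{i+1}y_i$ and the cycle $y_1\cdots y_{2r}$. Apply the ladder decomposition to the latter.

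Writing $[a,b]$ for a matrix unit, we obtain a formal identity
$$M_v-N_v=\sum\big([a,b]+[a',b']-[a,b']-[a',b]\big). \tag{5}$$
We call its terms *switches*. Taken over all $v\in D^+$, they have the following properties.

* A switch contains either no constants, or two constants forming a nonzero entry of $M_v-N_v$. In the latter case the constants lie on opposite sides and are different symbols.
* Each repeated pair, and each edge containing a variable, occurs with sign $+$ in exactly one switch. Distinct edges containing variables have distinct sets of variables.
* Each variable lies in $O(1)$ switches and each constant in $O(\varepsilon m)$. There are $O(\varepsilon m^2)$ switches in all.

**Step 2: three trades for each switch.** For each switch in (5), introduce one further variable $\xi$, and consider the trades
$$\begin{aligned}
T_1&=P_v(a,b)+(\xi-a)U, &&\text{exchanging }a\text{ and }\xi,\\
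T_2&=P_v(a',b')+(\xi-a')U, &&\text{exchanging }a'\text{ and }\xi,\\
T_3&=\sigma_vP_v(\xi,b)+(b'-b)U, &&\text{exchanging }b\text{ and }b'.
\end{aligned}$$
We regard each as a family of cells indexed by $u\in U$.

Taking $u=u_v$ shows that $P_v(\xi,b)\in T_1$ and $P_v(\xi,b')\in T_2$. Taking $u=0$ and $u=u_{-v}$ shows that $T_3$ contains $\sigma_vP_v(\xi,b)$ and $\sigma_vP_v(\xi,b')$. The two pairs of neighbouring cells
$$\big\{P_v(\xi,b),\ \sigma_vP_v(\xi,b)\big\},\qquad\big\{P_v(\xi,b'),\ \sigma_vP_v(\xi,b')\big\}$$
are the *contacts* of the switch.

The cells $P_v(a,b)$ and $P_v(a',b')$ are the *roots* of the switch. All its other cells depend on $\xi$. The constant roots are exactly the homes of the repeated pairs, so they are distinct good cells of $X_2$.

Let $\Phi$ be the family of all cells of all these trades, except for the constant roots.

**Step 3: distribution.** We claim that $\Phi$ has load $O(\varepsilon)$, and that each member is good with probability $1-O(\varepsilon)$. There are three cases.

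* Given $b$ and $b'$, each cell of $T_3$ is uniform on $\{\ell_0=b\}$ or on $\{\ell_0=b'\}$. So these cells form a well spread family, each uniform on $\Pi$ or a symbol line. Lemma 6 applies with $u=0$.
* The non-constant roots also form such a family. Lemma 6 applies to their trades, with $d=\xi-a$ or $d=\xi-a'$.
* For a constant root $p$ and $u\ne0$, the corresponding cell is uniform on the flat $p+Ru$. It is good with probability $1-O(\varepsilon)$, by Lemma 3(b). For fixed $u$, these cells together contribute at most
$$\frac{|X\cap(p'+Ru)|}{|Ru|}=O(\varepsilon)$$
to the load at any cell $p'$.

Moreover, each member of $\Phi$ is uniform on a flat, and each $\sigma_w$ maps flats to flats. Since $X$ is sparse, each member is near a cell of $X$ with probability $O(\varepsilon)$.

**Step 4: the only related pairs in $\Phi$ are the contacts.** Different roots in $\Phi$ have different sets of variables. A non-root depends on the variable $\xi$ of its own switch, on which no root and no cell of another switch depends. So it suffices to consider two non-roots of the same switch.

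*Both in the same trade.* They are $p+du$ and $p+du'$, with $u\ne u'$ and $d$ uniform. So they are not identically equal. At most one of $b,b'$ is constant, so Lemma 3(a) and Proposition 7 allow us to give the variables values for which $d=0$ and $p$ is good. By (2), neither cell is identically a neighbour of the other.

*One in $T_1$ and one in $T_2$.* At least one of $b,b'$ is a variable. Every cell of one of these two trades depends on it, and no cell of the other does.

*One cell $\varphi\in T_3$ and one cell $\psi\in T_1\cup T_2$.* Suppose $\psi=\sigma_w\varphi$ identically, with $|w|\le k$. The coefficient of $\xi$ in $\varphi$ is
$$\sigma_vP_v(1,0)=\gamma_{-v}^{-1}(1,-1).$$
So the coefficient of $\xi$ in $\ell_0(\psi)=\ell_w(\varphi)$ is $\gamma_w/\gamma_{-v}$. On the other hand, $\ell_0(\psi)$ is identically $a$, $a'$ or $\xi$.

In the first two cases, (1) gives $w=0$. Then one of $a,a'$ is identically equal to one of $b,b'$, which is false.

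In the third case, (1) gives $w=-v$. Then $\ell_{-v}(\varphi)=\xi$ and $\ell_0(\varphi)\in\{b,b'\}$, so $\psi$ and $\varphi$ are identically equal to the two cells of a contact. By the previous cases, no two members of $T_3$, and no two members of $T_1\cup T_2$, are identically equal. Hence $\{\psi,\varphi\}$ is that contact.

**Step 5: performing the trades.** Apply Lemma 5 with $K=O(1)$, with $\eta=O(\varepsilon)$, and with the following events:

* a member of $\Phi$ is not good;
* a member of $\Phi$ is near a cell of $X$;
* two members that have a common variable, and do not form a contact, are near.

We obtain values for which all cells of all trades, including the constant roots, are good and far from $X_1$. They are pairwise far except at the contacts. By (2), the two cells of a contact are distinct, and are neighbours only at the stated displacement.

By Proposition 7, all these cells and all their neighbours carry their base symbols in $L_1$. In particular, every variable has its value in $S$. Since the cells are good, all their neighbours occur in the $n\times n$ array at the corresponding displacements.

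First perform all trades of types $T_1$ and $T_2$. By Lemma 4, the square remains Latin and no pair count changes. For each switch, the cells $P_v(\xi,b)$ and $P_v(\xi,b')$ now carry $a$ and $a'$, respectively.

Now perform the trades $T_3$. The square again remains Latin. Every neighbour of a cell of $T_3$ carries its base symbol, except across the two contacts. The two contact cells of $T_3$ are matched to each other by the translation for $\ell_{-v}$ in Lemma 4. So all changes to pair counts cancel as in that lemma, apart from those at the contacts.

At the contacts, the $v$-pairs $(a,b)$ and $(a',b')$ become $(a,b')$ and $(a',b)$. Thus the net effect of the three trades is to subtract their switch from $M_v$, leaving the counts for every other displacement in $D^+$ unchanged.

By (5), the final count matrix is $N_v$ for every $v\in D^+$. The only cells that can differ from their base symbols are the holes, the cells of $X_1$, and the cells of these trades. There are $O(\varepsilon m^2)$ of them. ∎

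The order of constants is consistent. In both applications of Lemma 5, $K$ depends only on $k$, and $\eta$ can be taken to be $\varepsilon$ times a constant depending only on $k$. So we may choose $\varepsilon$, then $q$, and then $n_0$.

## 6. Counting

*Proof of Theorem 1.* Start with $L_2$ and perform $r=\lfloor\varepsilon m^2\rfloor$ further trades, one at a time.

Call $(p,y)\in\Pi\times R$ *admissible* if the cells $p+(y-\ell_0(p))u$, for $u\in U$, are good, pairwise far, and far from every cell that currently differs from its base symbol. By Lemma 4, an admissible trade $T(p,y)$ preserves the Latin property and all pair counts.

At every stage, $O(\varepsilon m^2)$ cells differ from their base symbols. For uniformly random $(p,y)$, each cell of the trade is uniform on $\Pi$. Distinct cells of the trade are unrelated, by the same argument as in Step 4 of Proposition 9. So by Lemma 3(a) and (3), at least $m^3/2$ choices are admissible at every stage.

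Comparing the final square with $L_2$ determines the $r|U|$ changed cells. At each step, $p$ is one of these cells and $y$ is its final entry. Hence each final square arises from at most $(r|U|)^r$ sequences of choices.

The number of strongly $k$-complete Latin squares of order $n$ is therefore at least
$$\left(\frac{m^3}{2r|U|}\right)^r\ge m^r\ge n^{\varepsilon n^2/2},$$
since $2\varepsilon|U|\le1$. ∎

## References

1. N. Alon and J. H. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.
2. P. Bartlett, Completions of ε-dense partial Latin squares, *J. Combin. Des.* 21 (2013); see also arXiv:1306.0342.
3. P. Keevash, The existence of designs, arXiv:1401.3665.
4. H. Davenport, *Multiplicative Number Theory*, 3rd ed., Springer, 2000.
5. T. Etzion, S. W. Golomb and H. Taylor, Tuscan-$k$ squares, *Adv. Appl. Math.* 10 (1989).
6. R. J. Friedlander, B. Gordon and M. D. Miller, On a group sequencing problem of Ringel, *Congr. Numer.* 21 (1978).
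7. B. Gordon, Sequences in groups with distinct partial products, *Pacific J. Math.* 11 (1961).
8. J. Higham, Row-complete Latin squares of every composite order exist, *J. Combin. Des.* 6 (1998).
9. A. Müyesser and A. Pokrovskiy, A random Hall–Paige conjecture, arXiv:2204.09666.
10. M. A. Ollis, Roman and Vatican crossover designs, arXiv:1911.12403.
11. M. A. Ollis and C. R. Tripp, The spectrum of group-based complete Latin squares, arXiv:1812.05526.
12. E. J. Williams, Experimental designs balanced for the estimation of residual effects of treatments, *Austral. J. Sci. Res. A* 2 (1949).
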